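# The first Kac–Weisfeiler conjecture in characteristics 2 and 3, and for subalgebras of $\mathfrak{gl}_d$ with $p\ge d/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martin, Stewart and Topley proved the first Kac–Weisfeiler conjecture for restricted subalgebras of $\mathfrak{gl}_d$ when $p$ exceeds an unspecified bound depending on $d$. We show that $p\ge d/2$ suffices. We also prove the conjecture for every restricted Lie algebra in characteristics 2 and 3. In every characteristic we prove it for algebras of dimension at most $4p+3$, for algebras of index at most 3, and for the Jacobson–Witt algebras $W(n)$, $n\ge3$. Finally, we prove the Premet–Skryabin conjecture on semisimple reduced enveloping algebras.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$, and let $\mathfrak g$ be a finite-dimensional restricted Lie algebra over $k$. For $\xi\in\mathfrak g^*$ put $\mathfrak g^\xi=\{x:\xi([x,\mathfrak g])=0\}$, and let $\operatorname{ind}\mathfrak g=\min_\xi\dim\mathfrak g^\xi$. Let $M(\mathfrak g)$ be the largest dimension of a simple $\mathfrak g$-module. The first Kac–Weisfeiler conjecture [VK] states that
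$$M(\mathfrak g)=p^{(\dim\mathfrak g-\operatorname{ind}\mathfrak g)/2}.\tag{KW1}$$

### Previous results

Veisfeiler and Kac [VK] proved KW1 for completely solvable algebras. The inequality $\ge$ always holds, by work of Mil'ner and of Premet and Skryabin [PS, 5.4].

Premet and Skryabin [PS, 4.2, 4.4] proved KW1 when some $\mathfrak g^\xi$ is a torus. In that case the reduced enveloping algebra $U_\chi(\mathfrak g)$ is semisimple for generic $\chi$, with $p^{\operatorname{ind}\mathfrak g}$ simple modules. They conjectured that semisimplicity conversely forces a toral stabiliser.

Martin, Stewart and Topley [MST] proved KW1 for restricted subalgebras of $\mathfrak{gl}_d(k)$ when $p>p_0(d)$. Their bound comes from the Lefschetz principle and is not explicit. Tikaradze's appendix to [MST] gives another proof for algebraic Lie algebras with $p\gg0$.

The recent paper of Ma and Premet [MP, §1.3] records both conjectures as open, and names $W(3)$ as a test case for KW1. I have not been able to consult the preprints [X1, X2] or the thesis [Sc] in full, so I cannot exclude overlap with them.

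### New results

**Theorem A.** *KW1 holds for $\mathfrak g$ in each of the following cases.*

- (a) *$p=2$ or $p=3$.*
- (b) *$\mathfrak g$ is a restricted subalgebra of $\mathfrak{gl}_d(k)$ and $p\ge d/2$.*
- (c) *$\dim\mathfrak g-\operatorname{ind}\mathfrak g<4p$.*
- (d) *$\operatorname{ind}\mathfrak g\le3$.*
- (e) *$\mathfrak g$ is a restricted subalgebra of $\operatorname{Lie}G$, where $G$ is connected reductive and $p$ is at least the Coxeter number of each simple factor.*
- (f) *$\mathfrak g=W(n)=\operatorname{Der}k[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p)$, with $n\ge3$.*

By (c) and (d), KW1 holds whenever $\dim\mathfrak g\le4p+3$. This bound does not involve a faithful representation.

**Theorem B.** *In every characteristic, the following are equivalent.*

- (i) *Some $\mathfrak g^\xi$ is a torus.*
- (ii) *Some $U_\chi(\mathfrak g)$ is semisimple.*
- (iii) *Some $U_\chi(\mathfrak g)$ has a simple projective module.*

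*Moreover, some $U_\chi(\mathfrak g)$ is simple if and only if $\operatorname{ind}\mathfrak g=0$.*

The last assertion was obtained in [MST] for $p\gg0$. I do not prove KW1 for arbitrary $\mathfrak g$ when $p\ge5$.

### Method

As in [PS], we deform the symmetric algebra $S(\mathfrak g)$ to the enveloping algebra $U(\mathfrak g)$. The idea of comparing these as adjoint modules goes back to Mil'ner and to Friedlander and Parshall [FP], but no equivariant symmetrisation exists in general. We show that it is enough to compare them under one element of a generic stabiliser at a time (§4). Sections 2 and 3 carry out this comparison.

## 2. Pure derivations

Write $U=U(\mathfrak g)$, with PBW filtration $U_e$, where $U_e=0$ for $e<0$. Write $S=\bigoplus S^e=k[\mathfrak g^*]$, and let $\operatorname{gr}_e:U_e\to S^e$ be the symbol map. The elements $\zeta(x)=x^p-x^{[p]}$ are central and primitive in $U$, and $\zeta$ is $p$-semilinear.

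A derivation $D$ of $\mathfrak g$ extends to $U$ and $S$. It is *restricted* if $D(x^{[p]})=(\operatorname{ad}x)^{p-1}Dx$ for all $x$. This is equivalent to $D\zeta(x)=0$, so it can be checked on a basis. Inner derivations are restricted.

**Definition.** A derivation $D$ is *pure* if
$$\operatorname{gr}_e(Du)(\xi)=0$$
whenever $u\in U$, $Du\in U_e$, and $\xi\in\mathfrak g^*$ vanishes on $D\mathfrak g$.

For such $\xi$ we have $(Df)(\xi)=0$ for every $f\in S$. So the condition is automatic for $u\in U_e$, and its content concerns $u$ of larger degree.

Let $K=k[D]/(D^p)$, with $D$ primitive. For $1\le N\le p$, let $J_N$ be the $K$-module with basis $v_0,\dots,v_{N-1}$, where $Dv_i=v_{i+1}$ and $v_N=0$. The next lemma is an infinitesimal analogue of the periodicity theorem of Almkvist and Fossum [AF].

**Lemma 1.** *If $d=ap+b$ with $0\le b<p$, then*
$$S^d(J_N)=v_0^{ap}S^b(J_N)\oplus F$$
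*for a free $K$-module $F$.*

*Proof.* The algebra $K$ is local and self-injective. Hence, if two terms of a short exact sequence are free, so is the third. The tensor product of a free module with any module is free.

For $N\ge2$, multiplication by $v_{N-1}$ gives an exact sequence
$$0\to S^{d-1}(J_N)\to S^d(J_N)\to S^d(J_{N-1})\to0.$$
For $1\le d<p$, the module $S^d(J_p)$ is a summand of $J_p^{\otimes d}$, so it is free. Descending induction on $N$ shows that $S^d(J_N)$ is free for $p-N+1\le d\le p-1$. In particular, $S^{p-1}(J_N)$ is free for $N\ge2$.

Put $R_N=S(J_N)/(v_0^p)$, with graded pieces $R_N^d$. We claim that $R_N^d$ is free for $d\ge p$. For $N=1$ it is zero. For $N\ge2$ there are exact sequences
$$0\to R_N^{d-1}\to R_N^d\to R_{N-1}^d\to0,$$
and $R_N^{p-1}=S^{p-1}(J_N)$ is free. The claim follows by induction on $N$ and $d$.

The quotient $S^d(J_N)/v_0^{ap}S^b(J_N)$ is filtered by the modules $R_N^{d-ip}$, $0\le i<a$. It is therefore free, and the quotient map splits. ∎

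**Proposition 2.** *Let $D$ be a restricted derivation with $D^p=0$. There is a $D$-equivariant linear isomorphism $\sigma:S\to U$ such that $\sigma(S^d)\subset U_d$ and $\operatorname{gr}_d\circ\sigma$ is the identity on $S^d$. In particular, $D$ is pure.*

*Proof.* The derivation $D^p$ of $U$ vanishes on $\mathfrak g$, so $U$ is a $K$-module. Decompose $\mathfrak g$ into Jordan blocks $V_1,\dots,V_s$.

On one block $V$, with generator $v_0$, use Lemma 1. For $f\in S^b(V)$ with $b<p$, put
$$\sigma(v_0^{ap}f)=\zeta(v_0)^a\operatorname{sym}(f).$$
Ordinary symmetrisation is defined because $b<p$. The formula is equivariant because $D\zeta(v_0)=0$. On the free summand $F$, use projectivity to lift the inclusion $F\to S^d$ through $U_d\to S^d$.

For $f_i\in S(V_i)$, put $\sigma(f_1\cdots f_s)=\sigma(f_1)\cdots\sigma(f_s)$. This defines the required map.

Finally, suppose $u=\sum\sigma(f_d)$ with $f_d\in S^d$, and $Du\in U_e$. Then $Df_d=0$ for $d>e$, and $\operatorname{gr}_e(Du)=Df_e$. Thus $D$ is pure. ∎

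## 3. Derivations of higher nilpotency order

We use the semisimplification of the category of finite-dimensional $k[z]/(z^p)$-modules, with $z$ primitive. See [EO] for the construction, and [Ka] for its application to Lie algebras with a nilpotent derivation. We need the following standard facts.

There is a $k$-linear symmetric monoidal functor $\Phi$ from this category to a semisimple symmetric tensor category $\mathrm{Ver}_p$. It kills $J_p$. The simple objects of $\mathrm{Ver}_p$ are $L_j=\Phi J_j$ for $1\le j<p$, and $L_1$ is the unit. We identify vector spaces with multiples of $L_1$. The $L_1$-isotypic part of $\Phi V$ is
$$\Phi_1V=V^z/(V^z\cap zV),\qquad V^z=\ker z.$$

Every constituent $L_l$ of $L_i\otimes L_j$ satisfies $l\equiv i+j-1\pmod2$. Hence multiplication by $(-1)^{j-1}$ on $L_j$ defines a monoidal natural automorphism $\tau$ of the identity functor.

We extend $\Phi$ to infinite direct sums.

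**Proposition 3.** *Let $D$ be a restricted derivation of $\mathfrak g$, let $q$ be a power of $p$, and put $z=D^q$. Assume that $z^p=0$, and that $z$ has no Jordan block on $\mathfrak g$ of odd size $j$ with $1<j<p$.*

*Then the Lie algebra $\mathfrak c=\mathfrak g^z/(\mathfrak g^z\cap z\mathfrak g)$ has a $p$-map for which the induced derivation $\bar D$ is restricted. If $\bar D$ is pure, then $D$ is pure.*

*Proof.* The derivation $z$ kills every $\zeta(x)$, so it is restricted. Hence $\mathfrak g^z$ is closed under the $p$-map.

Choose $c_i\in\mathfrak g^z$ whose classes $\bar c_i$ form a basis of $\mathfrak c$. Then $(\operatorname{ad}\bar c_i)^p$ is the inner derivation defined by the class of $c_i^{[p]}$. By Jacobson's theorem [SF, Theorem 2.2.3], there is a $p$-map on $\mathfrak c$ taking $\bar c_i$ to that class. The identity defining a restricted derivation holds for $\bar D$ on this basis, so $\bar D$ is restricted.

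By Proposition 2, the filtration of $U$ splits over $z$. Consequently $H=\Phi U$ is a bialgebra filtered by $H_d=\Phi U_d$, with associated graded bialgebra $B=\Phi S$. Since $D$ commutes with $z$, it acts on $H$, as both a derivation and a coderivation.

*Step 1: the algebra $B$.* Write
$$\mathfrak g=\mathfrak c_0\oplus V_1\oplus\dots\oplus V_s,$$
where $z\mathfrak c_0=0$ and $V_i$ is a Jordan block of size at least 2, with generator $v_i$. Then $\mathfrak c_0$ maps isomorphically onto $\mathfrak c$. Put $\mathfrak m=\bigoplus\Phi V_i$. By hypothesis, $\mathfrak m$ is a sum of objects $L_j$ with $j$ even.

The maps $V_i^{\otimes b}\to S^b(V_i)$ split for $b<p$. Together with Lemma 1, this shows that $B$ is generated by $\mathfrak c$, the elements $v_i^p$, and $\mathfrak m$. Let $B^+$ be the subalgebra generated by $\mathfrak c$ and the $v_i^p$. Let $I$ be the ideal generated by $\mathfrak m$. Then $B=B^++I$.

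Apply $\Phi$ to the projection $S\to S(\mathfrak g/z\mathfrak g)$. The resulting algebra map kills $\mathfrak m$, because its target is a multiple of $L_1$. It sends the $\bar c_i$ and the $v_i^p$ to algebraically independent elements. Therefore
$$B=B^+\oplus I,\qquad B^+=S(\mathfrak c)[v_1^p,\dots,v_s^p],$$
and $B^+$ is a polynomial algebra.

*Step 2: lifting $B^+$.* Give indeterminates $t_i$ degree $p$, and consider the filtered algebra map
$$U(\mathfrak c)[t_1,\dots,t_s]\to\Phi_1U\subset H,\qquad t_i\mapsto\zeta(v_i).$$
Its associated graded map is an isomorphism onto $B^+$. So it is a filtered isomorphism onto its image $H^+$, and $\operatorname{gr}H^+=B^+$.

The generators of $H^+$ are primitive, so $H^+$ is a sub-bialgebra. The derivation $D$ acts by $\bar D$ on $U(\mathfrak c)$ and kills the $t_i$.

*Step 3: a $D$-stable complement.* We construct a $D$-stable filtered decomposition
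$$H=H^+\oplus N,\qquad\operatorname{gr}N\subset I.\tag{1}$$
If $p=2$, then $\mathfrak m=0$ and we take $N=0$.

Let $p$ be odd. Write $\mu$ and $\Delta$ for multiplication and comultiplication, and put
$$\kappa=\mu\circ(1\otimes\tau)\circ\Delta:H\to H.$$
This map preserves the filtration and $H^+$. It commutes with $D$, because $\tau$ is natural.

Since $B$ is commutative and $\tau$ is monoidal, $\operatorname{gr}\kappa$ is an algebra endomorphism of $B$. It acts by $1+\tau$ on primitive subobjects. Thus it multiplies $\mathfrak c$ and the $v_i^p$ by 2, and it kills $\mathfrak m$. So it is invertible on $B^+$ and zero on $I$.

It follows that $\kappa$ is invertible on $H_d^+=H^+\cap H_d$ and nilpotent on $H_d/H_d^+$. Fitting's lemma gives $H_d=H_d^+\oplus N_d$, where $N_d$ is the generalised kernel of $\kappa$. The union $N$ of the $N_d$ is $D$-stable. Since $\operatorname{gr}N$ lies in the generalised kernel $I$ of $\operatorname{gr}\kappa$, we obtain (1).

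*Step 4: purity.* Suppose that $\bar D$ is pure. Let $Du\in U_e$ and $\xi(D\mathfrak g)=0$.

We have $zu=D^{q-1}Du\in U_e$, and $U_e$ has a $z$-stable complement in $U$. Hence $u=u_1+u_2$ with $u_1\in U_e$ and $zu_2=0$. The purity condition is automatic for $u_1$, so we may assume that $zu=0$.

Decompose the class of $u$ in $\Phi_1U$ as $u^++u^-$ according to (1). Both $Du^+$ and $Du^-$ lie in $H_e$.

Evaluation at $\xi$ is $z$-equivariant, so it induces an algebra map $\varepsilon:B\to k$. This map kills $I$. On $\mathfrak c$ it is a linear form $\bar\xi$ vanishing on $\bar D\mathfrak c$.

Write $u^+=\sum_\alpha u_\alpha t^\alpha$ with $u_\alpha\in U(\mathfrak c)$. By Step 2, $\bar Du_\alpha\in U(\mathfrak c)_{e-p|\alpha|}$. Therefore
$$\operatorname{gr}_e(Du)(\xi)=\varepsilon\big(\operatorname{gr}_e(Du^+)\big)=\sum_\alpha\operatorname{gr}_{e-p|\alpha|}(\bar Du_\alpha)(\bar\xi)\prod_i\xi(v_i)^{p\alpha_i}=0.\qquad∎$$

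**Corollary 4.** *A restricted derivation $D$ is pure if $D^{2p}=0$. If $p\le3$, every nilpotent restricted derivation is pure.*

*Proof.* If $D^{2p}=0$, take $z=D^p$. Its blocks have size at most 2, and $\bar D^p=0$. Apply Propositions 2 and 3.

If $p\le3$, the condition on block sizes is empty. We prove by induction on $a$, for all $\mathfrak g$ at once, that $D^{p^a}=0$ implies purity. Proposition 2 is the case $a=1$. For $a>1$, take $q=p^{a-1}$ in Proposition 3 and note that $\bar D^q=0$. ∎

## 4. A criterion for KW1

Let $\mathfrak g^\xi_\circ\subset\mathfrak g^\xi$ be the span of

- the elements $y^{[p]}$ with $y\in\mathfrak g^\xi$, and
- the elements $y\in\mathfrak g^\xi$ for which $\operatorname{ad}y$ is pure.

**Theorem 5.** *If $\dim(\mathfrak g^\xi/\mathfrak g^\xi_\circ)\le1$ for all $\xi$ in a Zariski dense subset of $\mathfrak g^*$, then KW1 holds for $\mathfrak g$.*

### The commutative side

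Fix a basis $x_1,\dots,x_n$ of $\mathfrak g$, and put $r=\operatorname{ind}\mathfrak g$. Let $L=\operatorname{Frac}S$ and $C=L^{\mathfrak g}$, where
$$x\cdot f=\sum_i[x,x_i]\,\partial f/\partial x_i.$$
The matrix $([x_i,x_j])$ has rank $n-r$ over $L$. Hence the kernel $\mathfrak h_L$ of $L\otimes\mathfrak g\to\operatorname{Der}L$ has dimension $r$.

The image of this map is closed under brackets. By the formulas of Jacobson and Hochschild, it is also closed under $p$-th powers. Jacobson's Galois theory for derivations [J, Ch. IV, §8] therefore gives $[L:C]=p^{n-r}$, and shows that $L$ and $\mathfrak g$ generate the ring $\operatorname{End}_CL$.

In particular $[C:L^p]=p^r$. Choose a $p$-basis $f_1,\dots,f_r$ of $C$ over $L^p$. Put $df=\sum_i\partial f/\partial x_i\otimes x_i$. The $df_j$ are linearly independent and lie in $\mathfrak h_L$, so they form a basis of it.

**Lemma 6.** *Let $c:\mathfrak g\to L$ be a linear map satisfying*
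$$c([x,y])=x\cdot c(y)-y\cdot c(x),\qquad c(x^{[p]})=x^{p-1}\cdot c(x).\tag{2}$$
*If its $L$-linear extension kills $\mathfrak h_L$, there is $g\in L$ with $c(x)=x\cdot g$ for all $x$.*

*Proof.* On $E=L\oplus Le$, define
$$x(f+f'e)=x\cdot f+f'c(x)+(x\cdot f')e.$$
By (2), this is a restricted representation, and $\mathfrak h_L$ acts by zero. Let $R$ be the ring of operators on $E$ generated by $L$ and $\mathfrak g$.

Number the basis so that $x_1,\dots,x_{n-r}$ span $L\otimes\mathfrak g$ modulo $\mathfrak h_L$. PBW straightening shows that $R$ is spanned over $L$ by the $p^{n-r}$ ordered monomials in these elements with exponents less than $p$.

Restriction to $L\subset E$ maps $R$ onto $\operatorname{End}_CL$, which has $L$-dimension $p^{n-r}$. So $R\cong\operatorname{End}_CL$ is semisimple, and $E\to E/L\cong L$ splits. The image of $1$ under a splitting is a $\mathfrak g$-invariant $e-g$, and this $g$ has the required property. ∎

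### Proof of Theorem 5

Let $Q$ and $Q_p$ be the fraction fields of the centre and the $p$-centre of $U$. By Zassenhaus [Z],
$$M(\mathfrak g)^2=p^n/[Q:Q_p].$$
We must prove that $[Q:Q_p]=p^r$.

*Reduction to a lifting problem.* Form the Rees algebra $\widetilde U=\bigoplus_d\hbar^dU_d\subset U[\hbar]$. It is free of rank $p^n$ over
$$\widetilde Z=k[\hbar,\hbar^p\zeta(x_1),\dots,\hbar^p\zeta(x_n)].$$
Let $\mathcal O$ be the discrete valuation ring $\widetilde Z_{(\hbar)}$, and put $A=\widetilde U\otimes_{\widetilde Z}\mathcal O$. Then $\mathcal O/\hbar\mathcal O=L^p$ and $A/\hbar A=L$. The adjoint action on $A$ reduces to the action on $L$ described above.

Consider the $\mathcal O$-linear map
$$\partial:A\to A^n,\qquad a\mapsto(x_i\cdot a)_i.$$
Its kernel has rank $[Q:Q_p]$, since $\operatorname{Frac}\mathcal O=Q_p(\hbar)$. The kernel of its reduction modulo $\hbar$ is $C$, which has dimension $p^r$ over $L^p$. It suffices to prove the following for every $m\ge1$:

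> $(*_m)$ Every $f\in C$ has a lift $a\in A$ with $\mathfrak g\cdot a\subset\hbar^mA$.

Indeed, these statements force every nonzero entry of the Smith normal form of $\partial$ to be a unit. The two kernels then have the same rank.

*The obstruction is alternating.* Statement $(*_1)$ is trivial. Assume $(*_m)$, and choose such lifts $a_j$ of the $f_j$. The maps
$$c_j(x)=\hbar^{-m}(x\cdot a_j)\bmod\hbar$$
satisfy (2). Extend them $L$-linearly.

The elements $\hbar x_i$ generate $A$ over $\mathcal O$, and $[\hbar x_i,a_j]\in\hbar^{m+1}A$. Hence $b\mapsto\hbar^{-m-1}[b,a_j]$ is an $\mathcal O$-linear derivation of $A$. It induces the derivation of $L$ taking $x_i$ to $c_j(x_i)$. Therefore
$$\pi_{ij}:=c_j(df_i)=\hbar^{-m-1}[a_i,a_j]\bmod\hbar,$$
so the matrix $\pi$ is alternating.

*The obstruction vanishes.* Choose $s\in\widetilde Z\setminus\hbar\widetilde Z$ such that, for all $j$,
$$sa_j=\sum_d\hbar^du_{j,d},\qquad u_{j,d}\in U_d.$$
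Let $\bar s\in S$ be the reduction of $s$. Since $\hbar^mA\cap\widetilde U=\hbar^m\widetilde U$, every $y\in\mathfrak g$ satisfies $[y,u_{j,d}]\in U_{d-m}$, and
$$\bar s\,c_j(y)=\sum_d\operatorname{gr}_{d-m}[y,u_{j,d}].\tag{3}$$

Take $\xi$ in the given dense set such that $\bar s(\xi)\ne0$, the $f_i$ are defined at $\xi$, and the $df_i(\xi)$ form a basis of $\mathfrak g^\xi$. Such $\xi$ are still dense. Consider the linear forms $y\mapsto c_j(y)(\xi)$ on $\mathfrak g^\xi$.

By (3), they vanish on $y$ whenever $\operatorname{ad}y$ is pure. By (2), they vanish on $y^{[p]}$ for $y\in\mathfrak g^\xi$, because the vector field defined by $y$ vanishes at $\xi$.

Thus they all vanish on $\mathfrak g^\xi_\circ$, and $\pi(\xi)$ has rank at most 1. An alternating matrix has even rank, so $\pi(\xi)=0$. By density, $\pi=0$.

Each $c_j$ therefore kills $\mathfrak h_L$. Lemma 6 gives $g_j\in L$ with $c_j(x)=x\cdot g_j$. If $b_j\in A$ lifts $g_j$, then $a_j-\hbar^mb_j$ lifts $f_j$ and is invariant modulo $\hbar^{m+1}$.

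The elements of $C$ having such a lift form an $L^p$-subalgebra. It contains all the $f_j$, so it equals $C$. This proves $(*_{m+1})$. ∎

## 5. Proof of Theorem A(a)–(e)

Call $\xi$ *regular* if $\dim\mathfrak g^\xi=\operatorname{ind}\mathfrak g$. For regular $\xi$, the restricted subalgebra $\mathfrak g^\xi$ is abelian, by the argument of Duflo and Vergne. Indeed, suppose $x,y\in\mathfrak g^\xi$ and $\eta([x,y])\ne0$. Let $V$ be a complement to $\mathfrak g^\xi$. The Pfaffian of $(\xi+t\eta)([\cdot,\cdot])$ on $V\oplus\langle x,y\rangle$ has a nonzero linear term in $t$, which contradicts regularity.

So for regular $\xi$ we have
$$\mathfrak g^\xi=\mathfrak t_\xi\oplus\mathfrak n_\xi,$$
where $\mathfrak t_\xi$ is a torus and $\mathfrak n_\xi$ consists of the $p$-nilpotent elements. The $p$-map is surjective on $\mathfrak t_\xi$, so $\mathfrak t_\xi\subset\mathfrak g^\xi_\circ$. Theorem 5 and Corollary 4 now give the following.

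**Corollary 7.** *Suppose KW1 fails for $\mathfrak g$. Then for every $\xi$ in some nonempty open set of regular forms, there is a two-dimensional subspace $P\subset\mathfrak n_\xi$ with $P\cap\mathfrak g^\xi_\circ=0$. In particular, $(\operatorname{ad}w)^{2p}\ne0$ and $w^{[p]}\neq0$ for every nonzero $w\in P$.*

**Lemma 8.** *Let $m\ge1$, and let $P$ be a two-dimensional space of commuting nilpotent operators on a finite-dimensional space $E$. If $w^m\ne0$ for all nonzero $w\in P$, then $\dim E\ge2m+1$.*

*Proof.* Put $E_i=P^iE$, $G_i=E_i/E_{i+1}$ and $h_i=\dim G_i$. By nilpotency, $h_i\ge1$ whenever $E_i\ne0$. This includes all $i\le m$.

First suppose that $h_j\ge2$ for $1\le j<m$. Then $\dim E\ge2m$. Equality would force $h_0=h_m=1$ and $E_{m+1}=0$. In that case $w\mapsto w^m$ is a binary form with values in the line $\operatorname{Hom}(G_0,E_m)$. It has a nontrivial zero, contrary to hypothesis.

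Otherwise, choose the least $j$ with $1\le j<m$ and $h_j=1$. If $a\in P$ and $aG_{j-1}\ne0$, then $G_j=aG_{j-1}$, and commutativity gives $G_{j+1}=aG_j$. Such an $a$ exists, so $h_{j+1}=1$.

Hence some nonzero $w\in P$ kills $G_j$. It also kills $G_{j-1}$, since otherwise $G_{j+1}=wG_j=0$. Thus $wE_i\subset E_{i+2}$ for all $i\ge j-1$, and
$$0\ne w^mE\subset w^{m-j+1}E_{j-1}\subset E_{2m-j+1}.$$
Since $h_1,\dots,h_{j-1}\ge2$, we get $\dim E\ge(2m-j+2)+(j-1)=2m+1$. ∎

Now suppose KW1 fails, and take $\xi$ and $P$ from Corollary 7. We show that none of (a)–(e) holds.

**(a)** If $p\le3$, Corollary 4 gives $P\subset\mathfrak g^\xi_\circ$, a contradiction.

**(b)** If $\mathfrak g\subset\mathfrak{gl}_d(k)$, apply Lemma 8 to $E=k^d$ with $m=p$. It gives $d\ge2p+1$.

**(c)** Let $w\in P$ be nonzero. Since $[w,\mathfrak g^\xi]=0$ and $(\operatorname{ad}w)^{2p}\ne0$, the operator $(\operatorname{ad}w)^{2p-1}$ is nonzero on $\mathfrak g/\mathfrak g^\xi$. Lemma 8 gives $\dim\mathfrak g/\mathfrak g^\xi\ge4p-1$. This dimension is even, so it is at least $4p$.

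**(d)** The $p$-map is semilinear and injective on $P$. So $P^{[p]}$ is a two-dimensional subspace of $\mathfrak g^\xi_\circ$. It meets $P$ trivially, and therefore $\operatorname{ind}\mathfrak g\ge4$.

**(e)** Every $p$-nilpotent element of $\operatorname{Lie}G$ is conjugate into the span $\mathfrak u$ of the positive root vectors. Under the hypothesis of (e), all roots have height less than $p$. So all brackets of $p$ elements of $\mathfrak u$ vanish. Root vectors have zero $p$-th power, and Jacobson's formula shows that the $p$-map vanishes on $\mathfrak u$. Hence it vanishes on $P$, a contradiction. ∎

## 6. The Jacobson–Witt algebras

Let $n\ge3$. Put $b=\lfloor(n-1)/2\rfloor$ and $a=n-b$, so that $a$ is $b+1$ or $b+2$. We prove Theorem A(f) in the explicit form
$$\operatorname{ind}W(n)=(a-b)p^b,\qquad M(W(n))=p^{(np^n-(a-b)p^b)/2}.$$
For example, $M(W(3))=p^{(3p^3-p)/2}$. Indices of Cartan type algebras were studied earlier by Krylyuk, and no novelty is claimed for the value of the index.

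Realise $\mathfrak g=W(n)$ as the derivation algebra of
$$\mathcal A=R[u_1,\dots,u_a]/(u_i^p-1),\qquad R=k[t_1,\dots,t_b]/(t_j^p).$$
Let $T$ be the torus spanned by the $u_i\,\partial/\partial u_i$. Its weight spaces are
$$\mathfrak g_\alpha=u^\alpha(R\otimes T\oplus\operatorname{Der}R),\qquad\alpha\in\mathbb F_p^a\subset T^*.$$
Regard $\mathfrak g_0^*$ as the space of forms vanishing on all other weight spaces. Let $\Omega\subset\mathfrak g_0^*$ be the open set defined by two conditions:

1. $\mathfrak g^\xi\cap\mathfrak g_\alpha=0$ for every $\alpha\ne0$.
2. No nonzero $Y\in\operatorname{Der}R$ satisfies $\xi([Y,R\otimes T])=0$.

**The set $\Omega$ is nonempty.** Choose a basis $\phi_0,\dots,\phi_{a-1}$ of $T^*$, and write $\alpha=\sum\alpha_j\phi_j$. For a general basis, all nonzero $\alpha\in\mathbb F_p^a$ satisfy
$$\alpha_{a-1}\ne0,\qquad(b+2)\alpha_0\ne\alpha_1.$$

Let $\int:R\to k$ extract the coefficient of $(t_1\cdots t_b)^{p-1}$. The pairing $\int fg$ is nondegenerate, and $\int Y(f)=-\int f\operatorname{div}Y$. Put
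$$\rho=1+t_1,\qquad\psi=\phi_0+\sum_{j=1}^bt_j\phi_j,\qquad\xi(A+Y)=\int\rho\,\psi(A),$$
for $A\in R\otimes T$ and $Y\in\operatorname{Der}R$.

For $X=u^\alpha(A+Y)$ and $X'=u^{-\alpha}(A'+Y')$, we have
$$\xi([X,X'])=\int\rho\,\psi\big(Y(A')-Y'(A)-\alpha(A)A'-\alpha(A')A\big).$$
Put $f=\psi(A)$ and $\lambda=Y(\rho)/\rho+\operatorname{div}Y+\alpha(A)$. Vanishing for all $A'$, with $Y'=0$, is equivalent to
$$\sum_{j=1}^bY(t_j)\phi_j+\lambda\psi+f\alpha=0.\tag{4}$$
Comparing coefficients gives
$$\lambda=-\alpha_0f,\qquad Y(t_j)=(\alpha_0t_j-\alpha_j)f.\tag{5}$$
For $\alpha=0$ this forces $Y=0$, which proves condition 2.

Now let $\alpha\ne0$ and $X\in\mathfrak g^\xi$. Write $\partial_j=\partial/\partial t_j$. Vanishing for all $Y'$, with $A'=0$, gives $\psi(\partial_jA)=0$. Hence
$$\phi_j(A)=\partial_jf\quad(1\le j\le b),\qquad\phi_0(A)=f-\sum_jt_j\partial_jf.\tag{6}$$

If $a=b+2$, the coefficient of $\phi_{b+1}$ in (4) gives $f=0$. By (5) and (6), $Y=0$ and $\phi_j(A)=0$ for $j\le b$. Finally $0=\lambda=\alpha_{b+1}\phi_{b+1}(A)$, so $X=0$.

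If $a=b+1$, then (5) and (6) give $\operatorname{div}Y+\alpha(A)=(b+1)\alpha_0f$. The first equation of (5) becomes
$$\left(\frac{\alpha_0t_1-\alpha_1}{1+t_1}+(b+2)\alpha_0\right)f=0.$$
The first factor is a unit of $R$. So $f=0$, and (5) and (6) give $X=0$. This proves condition 1.

**Stabilisers on $\Omega$.** Let $\xi\in\Omega$. Its stabiliser is $T$-stable, so it lies in $\mathfrak g_0$. Since $R\otimes T$ is abelian, condition 2 shows that $\mathfrak g^\xi$ is the orthogonal of $\operatorname{Der}R$ inside $R\otimes T$. It has dimension $(a-b)p^b$.

The $p$-map sends $R\otimes T$ into $T$. Hence every $p$-nilpotent $y\in\mathfrak g^\xi$ satisfies $y^{[p]}=0$.

**Density.** Let $G$ be the reduced algebraic group $\operatorname{Aut}\mathcal A$. Its Lie algebra consists of the derivations preserving the maximal ideal, so $\mathfrak g=\operatorname{Lie}G+\mathfrak g_0$.

At $(1,\xi)$ with $\xi\in\Omega$, the differential of $G\times\mathfrak g_0^*\to\mathfrak g^*$ has image
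$$(\operatorname{Lie}G)\cdot\xi+\mathfrak g_0^*=\mathfrak g\cdot\xi+\mathfrak g_0^*=\mathfrak g^*.$$
The last equality uses condition 1. So $G\Omega$ is dense in $\mathfrak g^*$, which gives the index. Since $G$ acts by restricted automorphisms, Corollary 7 gives KW1. ∎

## 7. Proof of Theorem B

The implication (i)⇒(ii) is the theorem of Premet and Skryabin quoted in §1, and (ii)⇒(iii) is clear.

Assume (iii), and let $V$ be a simple projective $U_\chi(\mathfrak g)$-module. For restricted modules $N$, the functor
$$\operatorname{Hom}_{\mathfrak g}(\operatorname{End}V,N)\cong\operatorname{Hom}_{\mathfrak g}(V,N\otimes V)$$
is exact. So $\operatorname{End}V$ is projective over the finite-dimensional Hopf algebra $U_0(\mathfrak g)$.

Let $\Lambda$ span the left integrals of $U_0(\mathfrak g)$. For every projective module $F$ we have $F^{\mathfrak g}=\Lambda F$, since this holds for the regular module. Thus $\mathrm{id}_V\in\Lambda\cdot\operatorname{End}V$.

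The map $U\to\operatorname{End}V$ is surjective and equivariant for the adjoint action. So there is $u\in U$ with $c=\Lambda\cdot u\ne0$. Let $\bar c\in S$ be the nonzero leading symbol of $c$.

Let $y\in\mathfrak g$ be nonzero with $y^{[p]}=0$. By PBW, $U_0(\mathfrak g)$ is a free left $k[y]/(y^p)$-module. Since $y\Lambda=0$, we get $\Lambda\in yU_0(\mathfrak g)$, and hence $c\in[y,U]$. By Proposition 2, $\operatorname{ad}y$ is pure. Therefore $\bar c(\xi)=0$ whenever $y\in\mathfrak g^\xi$.

Choose a regular $\xi$ with $\bar c(\xi)\ne0$. Then $\mathfrak g^\xi$ contains no nonzero $y$ with $y^{[p]}=0$. So $\mathfrak n_\xi=0$ and $\mathfrak g^\xi$ is a torus. This proves (i).

If some $U_\chi(\mathfrak g)$ is simple, then (i) holds, and therefore so does KW1. There is a simple module of dimension $p^{\dim\mathfrak g/2}$, so $\operatorname{ind}\mathfrak g=0$. Conversely, if $\operatorname{ind}\mathfrak g=0$, the theorem of Premet and Skryabin shows that the generic $U_\chi(\mathfrak g)$ is semisimple with one simple module, hence simple. ∎
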